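# Worst-case analysis of stochastic momentum in convex optimization is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Semidefinite programming gives the exact worst case of deterministic first-order methods on smooth convex functions. It was recently extended to gradient noise constrained only through its variance. For the stochastic differential equations that model these methods, the available systematic analyses give only upper bounds. We prove that no exact procedure exists. Given a step-size schedule for the stochastic heavy-ball equation with constant friction and isotropic noise, no algorithm approximates its worst-case expected error on smooth strongly convex functions within any constant factor. The same holds for the discrete method, and for general fixed-step methods on any fixed class of smooth convex functions. Hence no family of Lyapunov functions or linear matrix inequalities is complete. The proof programs the dynamics to multiply Gaussian vectors by noncommuting averaged Hessians, and then applies the theorem MIP\* = RE.

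## 1. Introduction

Momentum methods with noisy gradients are a standard way of solving large problems of the form

$$\min_{x\in\mathbf R^d} f(x),$$

where $f$ is smooth and convex. The simplest one is the stochastic version of Polyak's heavy-ball method [18]:

$$x_{k+1}=x_k+\alpha(x_k-x_{k-1})-\gamma_k\big(\nabla f(x_k)+\sigma\xi_k\big),\qquad x_{-1}=x_0. \tag{1.1}$$

Here $\alpha\in(0,1)$ is the momentum, the $\gamma_k\ge0$ are step sizes, and we take the $\xi_k$ independent with law $\mathcal N(0,I_d/d)$. For small step sizes, such methods are modeled by stochastic differential equations (SDEs) [14], [16, Section 4], in this case

$$\mathrm dX_t=V_t\,\mathrm dt,\qquad \mathrm dV_t=-\beta V_t\,\mathrm dt-h_t\big(\nabla f(X_t)\,\mathrm dt+d^{-1/2}\,\mathrm dB_t\big), \tag{1.2}$$

with $X_0=x_0$ and $V_0=0$. The friction $\beta>0$ is constant, $h_t\ge0$ is the step-size schedule, and $B_t$ is a standard Brownian motion. The noise is normalized so that its total variance does not depend on $d$.

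Moucer, Taylor and Bach [16] automated the search for Lyapunov functions for continuous-time models, using linear matrix inequalities (LMIs). For ordinary differential equations, their LMIs decide exactly whether a given quadratic function is a Lyapunov function. For SDEs they are only sufficient, because the Hessian term in Itô's formula is handled separately. The authors leave open how to bring such higher-order terms into a performance estimation problem.

We show that, for the variance term, the obstacle cannot be removed. Computing the worst case of (1.2), even roughly, is as hard as deciding whether a Turing machine halts.

### 1.1. Performance estimation problems

An *instance* $\mathcal I$ of (1.2) consists of rational numbers $0<\mu<L$, $\beta>0$ and $T>0$, and a schedule $h:[0,T]\to[0,1]$. The schedule is piecewise constant, with finitely many rational values and breakpoints. Let $\mathcal F_{\mu,L}$ be the class of $L$-smooth $\mu$-strongly convex functions, with minimizer $x_\star$ and minimum $f_\star$. We set

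$$\mathrm{wc}_d(\mathcal I)=\sup\big\{\mathbf E[f(X_T)-f_\star]:\ f\in\mathcal F_{\mu,L}(\mathbf R^d),\ \|x_0-x_\star\|\le1\big\},\qquad \mathrm{wc}(\mathcal I)=\sup_{d\ge1}\mathrm{wc}_d(\mathcal I).$$

Thus $\mathrm{wc}(\mathcal I)$ is the best dimension-free guarantee. An instance of (1.1) consists of rational $\mu,L,\alpha,\sigma$ and rational step sizes $\gamma_0,\dots,\gamma_{T-1}\in[0,1/L]$. Its worst case is defined in the same way from $x_T$.

### 1.2. Prior works

Performance estimation was introduced by Drori and Teboulle [3]. Taylor, Hendrickx and Glineur [22] proved that the worst case of a deterministic fixed-step method is the value of a semidefinite program (SDP), and that dimension $T+2$ suffices for $T$ steps. Related LMIs come from integral quadratic constraints [13], including in continuous time [4].

With noise, SDP upper bounds were developed in [21, 23, 19]. Grimmer and Shen [6] determined the exact worst case of stochastic gradient descent with short steps and bounded variance. The closest result to ours is due to Hu and Ouyang [7]. When the noise is unbiased with bounded variance but otherwise arbitrary, they characterize the achievable moments by an SDP of polynomial size. We show that prescribing an isotropic Gaussian law, as an SDE model does, makes the problem undecidable.

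The source of undecidability is the theorem MIP\* = RE of Ji, Natarajan, Vidick, Wright and Yuen [9], amplified by Yuen's parallel repetition theorem [24]. Goldbring and Hart [5] deduced from it that suprema of normalized traces of matrix polynomials are not computable. Section 2.3 adapts their observation to products of exponentials. For earlier undecidability results in the stability of linear systems, see [1].

Two further ingredients have classical roots. Linearizing a nonlinear map by adding noise goes back to Bussgang [2] and to dithering [25], and it underlies Gaussian smoothing [17]. Varying a matrix slowly with $\ln\|x\|$ is the device behind John's logarithmic spirals [10].

### 1.3. Contributions and organization

Section 2 provides three tools. A small Gaussian signal hidden in a large Gaussian noise feels only an averaged Hessian. The averaged Hessians of one function at different scales can be essentially arbitrary matrices. Products of exponentials of such matrices encode the halting problem.

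Section 3 contains the main result, Theorem 3.1. From a Turing machine and an integer $N$, we compute an instance of (1.2), or of (1.1), whose worst case is at least $N$ if the machine halts and at most $1/N$ otherwise. It follows that every sound system of certificates loses arbitrarily large factors. It also follows that the dimension of bad functions has no computable bound.

In that theorem, $\mu$ and $L$ are part of the instance. Section 4 fixes any $0\le\mu<L$ and proves the same gap for general fixed-step methods. The noise covariance may then depend on the state, subject to $\Sigma(x)\preceq I_d/d$.

The hard schedules are long and artificial. Our results exclude a general procedure, and they do not prevent tight analyses of particular schedules.

### 1.4. Assumptions

Functions in $\mathcal F_{\mu,L}$ are $C^2$, satisfy $\mu I\preceq\nabla^2f\preceq LI$, and have a minimizer. We write $\Phi$ for the set of $C^2$ functions $\phi$ with $\nabla\phi(0)=0$ and $\|\nabla^2\phi\|\le1$ everywhere. Matrix norms are operator norms, and $\mathrm{tr}=\frac1d\mathrm{Tr}$.

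A *contraction* is a real symmetric matrix of norm at most one. A *seed* is a random vector with law $\mathcal N(0,I_d/d)$, independent of everything drawn before. For a random vector $Z$, we write $|Z|_2=(\mathbf E\|Z\|^2)^{1/2}$.

## 2. From Gaussian noise to noncommuting matrices

All estimates in this section are independent of the dimension.

### 2.1. A small Gaussian signal only sees an averaged Hessian

**Lemma 2.1.** *Let $R:\mathbf R^d\to\mathbf R^d$ be $C^1$ and $1$-Lipschitz, and let $\zeta\sim\mathcal N(0,C)$. Set*

$$H=\mathbf E\,\mathrm DR(\zeta),\qquad F(y)=\tfrac12\,\mathbf E_\zeta\big[R(\zeta+y)-R(\zeta-y)\big].$$

*Then $F$ is odd and $1$-Lipschitz. If $y$ is a centered Gaussian vector with covariance at most $\rho^2C$, where $0\le\rho\le1$, then*

$$|F(y)-Hy|_2\le2\rho^2\sqrt{\mathrm{Tr}\,C}.$$

*Proof.* The first claim is immediate. The covariance of $y$ can be written $C^{1/2}Q^2C^{1/2}$ with $0\preceq Q\preceq\rho I$. We may therefore take $\zeta=C^{1/2}u$ and $y=C^{1/2}Qv$, with $u,v$ independent standard normal vectors.

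The vector $w=(I-Q^2)^{1/2}u+Qv$ is standard normal. Since $\|I-(I-Q^2)^{1/2}\|\le\rho^2$, we have $|\zeta+y-C^{1/2}w|_2\le\rho^2\sqrt{\mathrm{Tr}\,C}$. With $G(y)=\mathbf E_\zeta R(\zeta+y)$ and $\Psi(w)=R(C^{1/2}w)$, this gives

$$\big|G(y)-\mathbf E[\Psi(w)\mid v]\big|_2\le\rho^2\sqrt{\mathrm{Tr}\,C}.$$

Expand $\Psi=\sum_{\mathbf k}\psi_{\mathbf k}\mathrm{He}_{\mathbf k}$ in orthonormal Hermite polynomials, in an eigenbasis of $Q$ with eigenvalues $q_j$. Mehler's formula [8] gives

$$\mathbf E[\mathrm{He}_{\mathbf k}(w)\mid v]=\Big(\prod_jq_j^{k_j}\Big)\mathrm{He}_{\mathbf k}(v).$$

The constant term of $\Psi$ is $G(0)$. By Gaussian integration by parts, its linear term is $HC^{1/2}w$, whose conditional mean is $Hy$. All other terms are multiplied by at most $\rho^2$, and

$$\sum_{\mathbf k\ne0}\|\psi_{\mathbf k}\|^2\le\mathbf E\|\Psi(w)-\Psi(0)\|^2\le\mathrm{Tr}\,C.$$

Hence $|G(y)-G(0)-Hy|_2\le2\rho^2\sqrt{\mathrm{Tr}\,C}$. Apply this to $y$ and $-y$, and take half the difference. ∎

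The signal has size $\rho$ and the error has size $\rho^2$, without any bound on higher derivatives of $R$.

### 2.2. Averaged Hessians at different scales are unconstrained

For an integer $q\ge3$, define the scales $s_i=q^{i+1}$, $i=1,\dots,m$.

**Lemma 2.2.** *For all contractions $A_1,\dots,A_m$ of size $d$, there exists $\phi\in\Phi$ that vanishes on $\{\|x\|\le q\}$ and satisfies*

$$\big\|\mathbf E\nabla^2\phi(s_i\zeta)-A_i\big\|\le\frac{60}{\ln q},\qquad i=1,\dots,m,$$

*whenever $\zeta\sim\mathcal N(0,C)$ with $I_d/d\preceq C\preceq2I_d/d$.*

*Proof.* We take a quadratic form whose matrix varies slowly with $\ln\|x\|$ (see Appendix A). ∎

### 2.3. Products of exponentials encode the halting problem

A *script* is a finite list of instructions acting on a vector $z$, which starts at zero. Given contractions $A=(A_1,\dots,A_m)$, the instructions are:

- $\mathrm{Mul}(i,b)$, with $b=\pm1$: $\ z\leftarrow e^{bA_i}z$;
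- $\mathrm{Add}(c)$, with $c\ge0$ rational: $\ z\leftarrow z+c\xi$, for a new seed $\xi$.

We denote the output by $z(A)$. The *value* of the script is $\nu=\sup_{d,A}|z(A)|_2$.

Let $J$ be the number of instructions, and let $K=3^J(1+\sum c)$, where the sum runs over the Add instructions. Every intermediate vector is a centered Gaussian with covariance at most $K^2I_d/d$. Since $\|e^{A}-e^{A'}\|\le e\|A-A'\|$ for contractions, we also have

$$|z(A)-z(A')|_2\le JK\max_i\|A_i-A_i'\|. \tag{2.1}$$

A *game* $\mathcal G$ consists of a finite set of questions, a rational distribution $\pi$ on pairs $(p,p')$ of questions, an answer set $\{-1,1\}^r$, and a set of winning tuples $(p,p',a,a')$. Any finite answer set can be put in this form by adding answers that always lose.

A *measurement* is a family $(E_a)_a$ of positive semidefinite complex matrices that sum to the identity. It is *projective* if each $E_a$ is a projection. The entangled and synchronous values of the game are

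$$\omega^*(\mathcal G)=\sup\sum_{\text{winning}}\pi(p,p')\,\langle\psi,(E^p_a\otimes \tilde E^{p'}_{a'})\psi\rangle,\qquad \omega^s(\mathcal G)=\sup\sum_{\text{winning}}\pi(p,p')\,\mathrm{tr}(P^p_aP^{p'}_{a'}).$$

The suprema run over all finite dimensions, unit vectors $\psi$, measurements $E^p,\tilde E^{p'}$, and projective measurements $P^p$. We use two published results.

**Theorem 2.3** ([9], in the form stated in [5, Section 3]; see [12, Theorem 3.6] for the trace formula). *From a Turing machine $\mathsf M$ one can compute a game $\mathcal G$ with $\omega^s(\mathcal G)=1$ if $\mathsf M$ halts, and $\omega^*(\mathcal G)\le1/2$ otherwise.*

**Theorem 2.4** ([24, Theorem 1]). *Let $\mathcal G^n$ be the game in which $n$ independent copies of $\mathcal G$ are played in parallel and all must be won. There is a universal constant $c_0$ such that, if $\omega^*(\mathcal G)=1-\eta<1$ and $n\ge2$, then $\omega^*(\mathcal G^n)\le c_0\,r\,\eta^{-17}n^{-1/4}\log n$.*

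Tensor powers of projective measurements show that $\omega^s(\mathcal G^n)\ge\omega^s(\mathcal G)^n$. So the bound $1/2$ in Theorem 2.3 can be replaced by any prescribed rational $\delta>0$.

**Proposition 2.5.** *From a Turing machine $\mathsf M$ and an integer $N\ge1$, one can compute a script with $\nu\ge N$ if $\mathsf M$ halts, and $\nu\le1/N$ otherwise.*

*Proof.* Take the game above with $\delta=(2N^2)^{-2}$. We use one matrix $A_{p,j}$ for each question $p$ and each $j\le r$. Define

$$U^p_a=e^{ra_rA_{p,r}}\cdots e^{ra_1A_{p,1}},\qquad \kappa=(2\cosh2r)^{-r},\qquad E^p_a=\kappa\,(U^p_a)^\top U^p_a.$$

For each winning tuple $k=(p,p',a,a')$ with $\pi(p,p')>0$, let $M_k=U^p_a(U^{p'}_{a'})^\top$. Choose a rational $c_k>0$ with

$$0.9\,\kappa^2\pi(p,p')\le c_k^2\le\kappa^2\pi(p,p').$$

For each $k$ in turn, the script multiplies by $M_k^{-1}$, executes $\mathrm{Add}(c_k)$, and multiplies by $M_k$. Both products are sequences of Mul instructions. The output is $\sum_kc_kM_k\xi_k$, so that

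$$|z(A)|_2^2=\sum_kc_k^2\,\mathrm{tr}(M_kM_k^\top)=\sum_k\frac{c_k^2}{\kappa^2}\,\mathrm{tr}(E^p_aE^{p'}_{a'}). \tag{2.2}$$

*Suppose that $\mathsf M$ does not halt.* Every contraction $A$ satisfies $e^{2rA}+e^{-2rA}\preceq2\cosh(2r)I$. Summing over $a_r$, then over $a_{r-1}$, and so on, gives $\sum_aE^p_a\preceq I$. Add the defect to one outcome to obtain a measurement. This can only increase (2.2).

For $\psi=d^{-1/2}\sum_je_j\otimes e_j$ and real symmetric $E,E'$, we have $\langle\psi,(E\otimes E')\psi\rangle=\mathrm{tr}(EE')$. Therefore $\nu^2\le\omega^*(\mathcal G)\le\delta$.

*Suppose that $\mathsf M$ halts.* Take projective measurements $P^p$ whose value is arbitrarily close to one. Identifying $\mathbf C^d$ with $\mathbf R^{2d}$ makes them real symmetric and preserves $\mathrm{tr}(P^p_aP^{p'}_{a'})$. With $A_{p,j}=\sum_aa_jP^p_a$, we get

$$E^p_a=\kappa\sum_{a'}e^{2r\langle a,a'\rangle}P^p_{a'}\succeq(1+e^{-4r})^{-r}P^p_a.$$

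By (2.2), $\nu^2\ge0.9\,(1+e^{-4r})^{-2r}\ge1/4$.

Multiplying every $c_k$ by $2N$ gives the two claimed bounds. ∎

## 3. Step sizes can program the stochastic heavy ball

**Theorem 3.1.** *There is an algorithm that, given a Turing machine $\mathsf M$ and an integer $N\ge2$, returns an instance $\mathcal I$ of the SDE (1.2) with $1-\frac1N\le\mu<L\le1+\frac1N$ and the following properties.*

- *If $\mathsf M$ halts, then $\mathrm{wc}(\mathcal I)\ge N$, even when restricted to $x_0=x_\star$.*
- *If $\mathsf M$ does not halt, then $\mathrm{wc}(\mathcal I)\le1/N$.*

*The same statement holds for the discrete method (1.1).*

We translate so that $x_\star=0$. For an integer $n$ chosen later, let $\varepsilon=1/(4n)$, $\mu=1-\varepsilon$ and $L=1+\varepsilon$. The functions $f\in\mathcal F_{\mu,L}$ are then exactly those with

$$\nabla f(x)=x+\varepsilon R(x),\qquad R=\nabla\phi,\quad\phi\in\Phi.$$

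We will make the dynamics run any given script on the contractions $H_i=\mathbf E\nabla^2\phi(s_i\xi)$, where $\xi$ is a seed.

### 3.1. Four elementary moves

Consider the following operations on a position $x$ and a rescaled velocity $v$. The parameters $\gamma,s\ge0$ are rational, and $\xi$ is a new seed.

| Move | Effect |
|---|---|
| $\mathrm{Kick}(\gamma)$ | $v\leftarrow v-\gamma\nabla f(x)$ |
| $\mathrm{Shake}(s)$ | $v\leftarrow v+s\xi$ |
| $\mathrm{Half}$ | $(x,v)\leftarrow(x+v/2,\ v/2)$ |
| $\mathrm{Rest}$ | $(x,v)\leftarrow(x+v,\ 0)$ |

A long weak pulse of $h_t$ averages the noise out and produces a kick. A short strong pulse transmits almost only noise. The last two moves are free flights under friction.

**Lemma 3.2.** *Given a finite list of moves and a rational $\eta>0$, one can compute $(\beta,T,h)$ with the following property. Let $d\ge1$, let $\nabla f$ be $2$-Lipschitz with $\nabla f(0)=0$, and let $\|x_0\|\le1$. Let $x$ be the final position of the list started from $(x_0,0)$. Then $|X_T-x|_2\le\eta$ under a suitable coupling. The same holds for (1.1), with step sizes in $[0,1/2]$.*

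*Proof.* Each move is realized by one interval on which $h_t$ is constant (see Appendix B.1). ∎

### 3.2. Two bounces apply an averaged Hessian

For $s>0$ and $b=\pm1$, a *bounce* is the sequence

$$\mathrm{Kick}(2-2b),\quad\mathrm{Shake}(2s),\quad\mathrm{Half},\quad\mathrm{Kick}(2),\quad\mathrm{Rest}.$$

Start it from $(y,0)$, and call its seed $\zeta$. After Half, the position is $x=y-(1-b)\nabla f(y)+s\zeta$ and the velocity is $x-y$. The bounce therefore ends at $(y',0)$ with $y'=2x-y-2\nabla f(x)$. In other words,

$$x=by+s\zeta-(1-b)\varepsilon R(y),\qquad y'=-y-2\varepsilon R(x). \tag{3.1}$$

The point travels to distance about $s$ and comes back. The large noise $s\zeta$ cancels, except inside the nonlinearity $R$.

We translate a script into a list of moves as follows.

- Begin with $\mathrm{Kick}(1)$, Rest. This sends $x_0$ to $-\varepsilon R(x_0)$, which has norm at most $\varepsilon$.
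- Replace $\mathrm{Add}(c)$ by $\mathrm{Shake}(c)$, Rest.
- Replace $\mathrm{Mul}(i,b)$ by $2n$ bounces with parameters $(s_i,b)$.

**Proposition 3.3.** *Assume $s_1\ge K$. For all $d$, all $\phi\in\Phi$ and all $\|x_0\|\le1$, the final position $x$ of this list satisfies*

$$|x-z(H)|_2\le Je^{3J}\Big(\frac{2K^2}{s_1}+\frac{8s_m}{\sqrt n}\Big),$$

*where the script uses the same seeds for its Add instructions.*

*Proof.* An Add instruction leaves the error unchanged. Consider $\mathrm{Mul}(i,b)$, and write $s=s_i$.

*Two consecutive bounces.* Let them map $y\mapsto y'\mapsto y''$, with seeds $\zeta,\zeta'$ and turning points $x,x'$. By (3.1),

$$y''=y+2\varepsilon R(x)-2\varepsilon R(x').$$

Since $\|R(u)\|\le\|u\|$, (3.1) also gives

$$\|x-(s\zeta+by)\|\le2\varepsilon\|y\|,\qquad\|x'-(s\zeta'-by)\|\le2\varepsilon(\|x\|+\|y'\|).$$

As $\varepsilon\le1/4$, we have $\|x\|\le\frac32\|y\|+s\|\zeta\|$ and $\|y'\|\le\frac74\|y\|+\frac12s\|\zeta\|$. Hence

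$$y''=y+2\varepsilon\big[R(s\zeta+by)-R(s\zeta'-by)\big]+r,\qquad\|r\|\le\frac2{n^2}\big(\|y\|+s\|\zeta\|\big).$$

Let $F(y)=\frac12\mathbf E_\zeta[R(s\zeta+y)-R(s\zeta-y)]$. Conditionally on the past, the middle term has mean $4\varepsilon F(by)=\frac bnF(y)$. Its variance is at most $8\varepsilon^2s^2\le s^2/n^2$, because $R$ is $1$-Lipschitz. The position $y_k$ after $k$ pairs of bounces thus satisfies

$$y_{k+1}=y_k+\frac bnF(y_k)+\chi_k+r_k,$$

where the $\chi_k$ are martingale differences, $|\chi_k|_2\le s/n$, and $|r_k|_2\le2(|y_k|_2+s)/n^2$.

*Comparison with the script.* Let $z_0$ be the state of the script before this instruction. Set $z_k=(I+\frac bnH_i)^kz_0$ and $u_k=|y_k-z_k|_2$. For $k\le n$, the vector $z_k$ is a centered Gaussian with covariance at most $K^2I_d/d$. Lemma 2.1, with $C=s^2I_d/d$ and $\rho=K/s$, gives

$$|F(y_k)-H_iz_k|_2\le u_k+2K^2/s.$$

Sum the two recursions, and use the orthogonality of the $\chi_k$ and the bound $|y_k|_2\le u_k+K$. For $k\le n$ we obtain

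$$u_k\le u_0+\frac{2K^2}s+\frac s{\sqrt n}+\frac{2(K+s)}n+\frac3n\sum_{j<k}u_j.$$

We apply the discrete Grönwall inequality. Using $\|(I+\frac bnH_i)^n-e^{bH_i}\|\le2/n$ and $K\le s$, we get

$$|y_n-e^{bH_i}z_0|_2\le e^3\Big(u_0+\frac{2K^2}{s_1}+\frac{7s_m}{\sqrt n}\Big).$$

Iterating over the $J$ instructions, from an initial error at most $\varepsilon$, proves the claim. ∎

*Proof of Theorem 3.1.* Apply Proposition 2.5 with $4N$ in place of $N$, and let $\eta=1/(4N)$. First choose $q\ge3$ such that

$$q^2\ge K,\qquad\frac{60JK}{\ln q}\le\eta,\qquad\frac{2Je^{3J}K^2}{q^2}\le\eta.$$

Next choose $n\ge N$ such that $8Je^{3J}s_m/\sqrt n\le\eta$. Finally apply Lemma 3.2 to the resulting list of moves, with tolerance $\eta$. All these choices are computable. For every dimension, every $f\in\mathcal F_{\mu,L}$ and every $\|x_0\|\le1$, they give

$$|X_T-z(H)|_2\le3\eta.$$

If $\mathsf M$ does not halt, then $|z(H)|_2\le\nu\le\eta$, since the $H_i$ are contractions. Hence $|X_T|_2\le1/N$, and $\mathbf E[f(X_T)-f_\star]\le L/(2N^2)\le1/N$.

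If $\mathsf M$ halts, choose contractions $A$ with $|z(A)|_2\ge3N$, and take $\phi$ from Lemma 2.2. By (2.1), $|z(H)|_2\ge3N-\eta$. Hence $|X_T|_2\ge2N$, and $\mathbf E[f(X_T)-f_\star]\ge2\mu N^2\ge N$. This holds in particular for $x_0=0$.

The discrete case is identical. ∎

*Remark 3.4.* Momentum is essential here. For the first-order SDE $\mathrm dX_t=-h_t(\nabla f(X_t)\,\mathrm dt+d^{-1/2}\mathrm dB_t)$, Itô's formula gives

$$\frac{\mathrm d}{\mathrm dt}\mathbf E\|X_t-x_\star\|^2\le-2\mu h_t\,\mathbf E\|X_t-x_\star\|^2+h_t^2,$$

with equality for $f=\frac\mu2\|\cdot\|^2$. Its worst case in distance is therefore explicit. Nonquadratic functions are essential too, since all the $H_i$ coincide when $f$ is quadratic.

### 3.3. No family of Lyapunov functions is complete

The undecidability comes from the supremum over dimensions.

**Proposition 3.5.** *Given $\mathcal I$, $d$ and a rational $\eta>0$, one can compute $\mathrm{wc}_d(\mathcal I)$ up to an error $\eta$.*

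*Proof.* We reduce the problem to a semialgebraic one (see Appendix B.2). ∎

Call *certificate system* any algorithm that checks finite certificates of statements "$\mathrm{wc}(\mathcal I)\le w$", with $w$ rational, and accepts only true statements. Examples include finitely described Lyapunov functions verified by LMIs, and hierarchies of SDP or sum-of-squares relaxations. So do formal proofs in any recursively axiomatized theory that is sound for these statements.

**Corollary 3.6.** *The following hold for both (1.1) and (1.2).*

1. *Deciding whether $\mathrm{wc}(\mathcal I)>w$ is complete for the class of recursively enumerable problems.*
2. *For every $C\ge1$, no algorithm approximates $\mathrm{wc}(\mathcal I)$ within a factor $C$.*
3. *For every certificate system and every $N\ge2$, there is an instance with $\mathrm{wc}(\mathcal I)\le1/N$ for which no bound $w<N$ has a certificate.*
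4. *For every $C\ge1$, there is no computable function $D$ such that $\max_{d\le D(\mathcal I)}\mathrm{wc}_d(\mathcal I)\ge\mathrm{wc}(\mathcal I)/C$ for all $\mathcal I$.*

*Proof.* By Proposition 3.5, a search over dimensions and tolerances terminates exactly when $\mathrm{wc}(\mathcal I)>w$. Together with Theorem 3.1, this proves 1.

For 2, take $N>C$ in Theorem 3.1. The approximation exceeds one exactly when $\mathsf M$ halts.

If 3 failed for some $N$, then $\mathsf M$ would run forever exactly when its instance has a certificate with $w<N$. The nonhalting machines would be recursively enumerable, which is false.

If 4 failed, take $N>2C$ and compute $\max_{d\le D(\mathcal I)}\mathrm{wc}_d(\mathcal I)$ to accuracy $1/4$. This maximum is above $2$ if $\mathsf M$ halts and at most $1/2$ otherwise, so we would decide halting. ∎

## 4. Fixing the class of functions does not restore decidability

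We now fix $\mu$ and $L$, and we allow state-dependent noise with a dominated covariance, as in [16, Section 3]. Consider the fixed-step methods

$$x_k=x_0-\sum_{j<k}\gamma_{kj}\big(\nabla f(x_j)+\Sigma(x_j)^{1/2}w_j\big),\qquad k=1,\dots,T. \tag{4.1}$$

The coefficients $\gamma_{kj}$ are rational, of either sign, and the $w_j$ are independent standard normal vectors. A covariance $\Sigma$ is *admissible* if it is measurable and $0\preceq\Sigma(x)\preceq I_d/d$ for all $x$.

These methods are also SDE models with memory. The process $X_t=x_{\lfloor t\rfloor}$ solves

$$X_t=x_0-\int_0^{\lfloor t\rfloor}\gamma_{\lfloor t\rfloor\lfloor u\rfloor}\big(\nabla f(X_u)\,\mathrm du+\Sigma(X_u)^{1/2}\,\mathrm dB_u\big).$$

**Theorem 4.1.** *Fix rational $0\le\mu<L$. There is an algorithm that, given a Turing machine $\mathsf M$ and an integer $N\ge2$, returns a method (4.1) with the following properties.*

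- *If $\mathsf M$ halts, then $\mathbf E[f(x_T)-f_\star]\ge N$ for some $d$ and some $f\in\mathcal F_{\mu,L}$, with $x_0=x_\star$ and $\Sigma\equiv I_d/d$.*
- *If $\mathsf M$ does not halt, then $\mathbf E[f(x_T)-f_\star]\le1/N$ for all $d$, all $f\in\mathcal F_{\mu,L}$, all $\|x_0-x_\star\|\le1$ and all admissible $\Sigma$.*

*Proof.* The method runs the script of Proposition 2.5 by randomized finite differences. The new difficulty is that $\Sigma$ may be singular, so the available noise need not dominate the signals as Lemma 2.1 requires. The method therefore first builds a richer noise, whose covariance solves a fixed-point equation. The details are in Appendix C. ∎

The worst case is thus inapproximable on every class $\mathcal F_{\mu,L}$ with $\mu<L$, including smooth convex functions. This is true both for additive isotropic noise and for the supremum over admissible covariances.

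## 5. Conclusion and future work

Deterministic performance estimation is exact because only finitely many inner products matter. The same is true of noise constrained only through its variance [7]. Isotropic Gaussian noise also reveals normalized traces of products of Hessians, and these are rich enough to encode the halting problem. Any effective analysis of general SDE models must therefore be conservative, by factors that cannot be bounded uniformly.

Several questions remain open. Our heavy-ball instances have a condition number that depends on the machine, and we do not know whether (1.2) is undecidable for a fixed ratio $L/\mu$. Our schedules oscillate, so monotone or constant step sizes may still admit exact analyses. Finally, the results do not apply to deterministic methods that use Hessians, or to noise whose law is left free.

## Appendix A. Proof for Lemma 2.2

Let $\ell=\ln q\ge1$ and $A_0=0$. Let $\theta(u)=6u^5-15u^4+10u^3$ on $[0,1]$, extended by $0$ on the left and by $1$ on the right. This function is $C^2$ and nondecreasing, with $|\theta'|\le2$ and $|\theta''|\le6$. Define

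$$A(t)=\sum_{i=1}^m\theta\Big(\frac t\ell-i\Big)(A_i-A_{i-1}).$$

Each $A(t)$ is a convex combination of two consecutive $A_i$. Moreover, $A(t)=0$ for $t\le\ell$, and

$$A(\ln s_i)=A_i,\qquad\|A'\|\le4/\ell,\qquad\|A''\|\le12/\ell^2.$$

The function $\psi(x)=\frac12x^\top A(\ln\|x\|)x$ is $C^2$ and vanishes for $\|x\|\le q$. With $u=x/\|x\|$, and with $A,A',A''$ evaluated at $\ln\|x\|$,

$$\nabla^2\psi(x)=A+A'uu^\top+uu^\top A'+\tfrac12(u^\top A''u)\,uu^\top+\tfrac12(u^\top A'u)(I-2uu^\top).$$

Hence $\|\nabla^2\psi(x)-A(\ln\|x\|)\|\le10/\ell+6/\ell^2\le16/\ell$. The function $\phi=\psi/(1+16/\ell)$ thus belongs to $\Phi$, and $\|\nabla^2\phi-\nabla^2\psi\|\le16/\ell$. It follows that

$$\big\|\mathbf E\nabla^2\phi(s_i\zeta)-A_i\big\|\le\frac{32}\ell+\frac4\ell\,\mathbf E\big|\ln\|\zeta\|\big|.$$

To bound the last term, use $|\ln t|\le t+2t^{-1/2}$. We have $\mathbf E\|\zeta\|\le\sqrt2$. Writing $\zeta=C^{1/2}g$ with $g$ standard normal, we also have $\|\zeta\|^2\ge\frac1d\sum_jg_j^2$. By convexity of $t\mapsto t^{-1/4}$,

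$$\mathbf E\|\zeta\|^{-1/2}\le\mathbf E|g_1|^{-1/2}<2.$$

So $\mathbf E|\ln\|\zeta\||<6$, which proves the lemma. ∎

## Appendix B. Proofs for the heavy ball

### B.1. Proof for Lemma 3.2

Let $\delta$ be the inverse of a large integer. Set $\beta=\delta^4$, $v=V/\beta$, $h=\beta\bar h$ and $W=-d^{-1/2}B$. The SDE (1.2) becomes

$$\mathrm dX=\beta v\,\mathrm dt,\qquad\mathrm dv=-\beta v\,\mathrm dt-\bar h\,\nabla f(X)\,\mathrm dt+\bar h\,\mathrm dW.$$

We assign one time interval to each move.

| Move | Duration | Value of $\bar h$ |
|---|---|---|
| $\mathrm{Kick}(\gamma)$ | $\delta^{-2}$ | $\gamma\delta^2$ |
| $\mathrm{Shake}(s)$ | $\delta^2$ | $s/\delta$ |
| Half | $\lceil\delta^{-4}\ln2\rceil$ | $0$ |
| Rest | $\delta^{-5}$ | $0$ |

For small $\delta$ we have $h\le1$. Below, $O(\cdot)$ refers to the norm $|\cdot|_2$. Its constants are computable from the list of moves and independent of $d$, $f$ and $\delta$. Let $\Lambda=1+|(X,v)|_2$ at the start of an interval.

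During a Kick or a Shake, $\int\beta\,\mathrm dt\le\delta^2$, while $\int\bar h\,\mathrm dt$ and $\int\bar h^2\,\mathrm dt$ are $O(1)$. Grönwall's inequality gives $(X_t,v_t)=O(\Lambda)$ throughout. So $X$ moves by $O(\delta^2\Lambda)$, and friction changes $v$ by $O(\delta^2\Lambda)$. The remaining terms are as follows.

- In a Kick, the gradient term equals $-\gamma\nabla f(X_{\rm start})+O(\delta^2\Lambda)$, and the noise term has norm $\gamma\delta$.
- In a Shake, the gradient term is $O(\delta\Lambda)$, and the noise term is exactly $s$ times a seed.

When $\bar h=0$, the state after time $t$ is $\big(X+(1-e^{-\beta t})v,\ e^{-\beta t}v\big)$. Here $e^{-\beta t}=\frac12+O(\delta^4)$ for Half, and $e^{-\beta t}\le\delta$ for Rest.

Each interval therefore performs its move up to an error $O(\delta\Lambda)$. For a fixed seed, the moves are Lipschitz maps of the state. Induction along the list shows that $\Lambda=O(1)$ and that the final error is $O(\delta)$. We choose $\delta$ so that this error is at most $\eta$.

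For the discrete method, note that all durations are multiples of $\Delta=\delta^2$. Consider the scheme

$$v_{k+1}=(1-\beta\Delta)v_k-\Delta\bar h_k\big(\nabla f(x_k)+\xi_k/\delta\big),\qquad x_{k+1}=x_k+\beta\Delta v_{k+1}.$$

It is (1.1) with $\alpha=1-\delta^6$, $\gamma_k=\delta^4h_k$ and $\sigma=1/\delta$. The estimates for Kick and Shake hold with sums in place of integrals, and with the seed $-\xi_k$ in a Shake. A free flight of $k$ steps maps $(x,v)$ to $\big(x+\alpha(1-\alpha^k)v,\ \alpha^kv\big)$, which again realizes Half and Rest up to $O(\delta\Lambda)$. ∎

### B.2. Proof for Proposition 3.5

Take $x_\star=0$ and $f_\star=0$. In the continuous case, replace (1.2) by its Euler–Maruyama scheme on a rational grid that contains the breakpoints of $h$. The standard mean-square error bound [11] depends only on the mesh, $L$, $\beta$ and $T$, so it is computable and uniform in $f$ and $x_0$.

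Next replace the Gaussian increments by finitely supported vectors with rational values and rational probabilities, close to them in $|\cdot|_2$. Since $\nabla f$ is $L$-Lipschitz, the resulting error is again uniformly controlled. These errors transfer to the objective through

$$|\mathbf Ef(X)-\mathbf Ef(X')|\le L\,(|X|_2+|X'|_2)\,|X-X'|_2.$$

The new problem involves finitely many triples $(x_j,g_j,f_j)$, one for each node of a scenario tree and one for the minimizer. By [22, Theorem 4], they come from an $L$-smooth $\mu$-strongly convex function on $\mathbf R^d$ if and only if they satisfy a finite list of quadratic inequalities.

Requiring $f$ to be $C^2$ does not change the supremum. Indeed, mollifying $f$ and subtracting an affine function preserves the class and the minimizer, and changes $\nabla f$ uniformly by as little as we wish.

We are left with maximizing a linear function over a semialgebraic set with rational data. The supremum is finite, and it can be approximated by bisection using Tarski's decision procedure [20]. ∎

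## Appendix C. Proof for Theorem 4.1

Let $\lambda_0=(L+\mu)/2$ and $\lambda_1=(L-\mu)/2$. Choose an integer $N'\ge8$ such that

$$\frac L{N'}+\frac{9L}{N'^2}\le\frac1N,\qquad\frac{\lambda_0}2\Big(\frac{N'}2-4\Big)^2\ge N.$$

Take the script of Proposition 2.5 for $N'$. Then choose $q\ge3$ with $60JK\le\ln q$ and $2K^2\le q$.

Given $f$, $x_0$ and $\Sigma$, let $S=\Sigma(x_0)$ and

$$\phi(z)=\frac1{\lambda_1}\Big(f(x_0+z)-\langle\nabla f(x_0),z\rangle-\frac{\lambda_0}2\|z\|^2\Big).$$

Then $\phi\in\Phi$. We put $R=\nabla\phi$ and $R_i(z)=R(s_iz)/s_i$. For a covariance $C$, we put $H_i(C)=\mathbf E\nabla^2\phi(s_i\zeta)$ with $\zeta\sim\mathcal N(0,C)$.

**Step 1: programs.** A *program* is a finite list of vectors. Each one is a new draw from $\mathcal N(0,S)$, a rational linear combination of earlier vectors, or the value of $R$ at an earlier vector. The output is Lipschitz with respect to perturbations of any of these vectors, with a computable constant.

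A method (4.1) can reproduce any program to any accuracy in $|\cdot|_2$, uniformly in $d,f,x_0,\Sigma$. Indeed, if $g_1,\dots,g_4$ are four noisy gradients at $x_0$, then $\frac12(g_1-g_2+g_3-g_4)$ is exactly a new draw from $\mathcal N(0,S)$. Moreover, the mean of $n$ noisy gradients at one point is within $n^{-1/2}$ of the true gradient. This gives $R(z)$ from queries at $x_0+z$ and $x_0$.

Call a law, depending on $(d,f,x_0,\Sigma)$, *samplable* if for every rational $\eta>0$ one can compute a single program whose output is always within $\eta$ of it in the Wasserstein distance $\mathcal W_2$. By the Lipschitz property, feeding a program with independent draws from samplable laws produces a samplable law.

**Step 2: multiplication.** Let $\zeta_1,\dots,\zeta_n$ be new independent draws from $\mathcal N(0,C)$. For a rational $t>0$, define

$$P_i(y)=\frac t{2n}\sum_{j=1}^n\big[R_i(\zeta_j+y/t)-R_i(\zeta_j-y/t)\big].$$

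This map is $1$-Lipschitz in $y$. Suppose that $y$ is a centered Gaussian, independent of the $\zeta_j$, with covariance at most $\Gamma^2C$, where $\Gamma\le t$. Conditionally on $y$, the vector $P_i(y)$ is a mean of $n$ independent terms of norm at most $\|y\|$. Lemma 2.1, applied to $R_i$ and $y/t$, gives

$$|P_i(y)-H_i(C)y|_2\le\Big(\frac{2\Gamma^2}t+\frac\Gamma{\sqrt n}\Big)\sqrt{\mathrm{Tr}\,C}. \tag{C.1}$$

**Step 3: a self-consistent noise.** Define

$$\mathcal T(C)=S+\frac1{4m^2}\sum_{i=1}^mH_i(C)\,C\,H_i(C).$$

We claim that $\mathcal T$ is $\frac12$-Lipschitz for $\mathcal W_2$ on centered Gaussian laws.

Let $(\zeta,\zeta')$ be an optimal coupling of $\mathcal N(0,C)$ and $\mathcal N(0,C')$. Its cost depends only on second moments, so we may take it jointly Gaussian. By integration by parts, $H_i(C)\zeta$ and $H_i(C')\zeta'$ are the orthogonal projections of $R_i(\zeta)$ and $R_i(\zeta')$ onto the linear functions of $(\zeta,\zeta')$. Hence

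$$|H_i(C)\zeta-H_i(C')\zeta'|_2\le|R_i(\zeta)-R_i(\zeta')|_2\le|\zeta-\zeta'|_2.$$

Using $m$ independent copies of the coupling and a common draw from $\mathcal N(0,S)$ gives the Lipschitz constant $\sqrt m/(2m)\le1/2$, as claimed.

Let $C_0=0$ and $C_{k+1}=\mathcal T(C_k)$. Since $\mathrm{Tr}\,S\le1$, these laws converge to a fixed point $\mathcal N(0,C)$, with error at most $2^{1-k}$. By induction, $C_k\preceq2I_d/d$.

Suppose that $\mathcal N(0,C_k)$ is samplable. Take $\xi\sim\mathcal N(0,S)$ and $y_1,\dots,y_m\sim\mathcal N(0,C_k)$, all independent. By (C.1) with $\Gamma=1$, the vector $\xi+\frac1{2m}\sum_iP_i(y_i)$ approximates a draw from $\mathcal N(0,C_{k+1})$ as closely as we wish. So $\mathcal N(0,C_{k+1})$ is samplable. The construction is effective in $k$, hence $\mathcal N(0,C)$ is samplable too.

Writing $H_i=H_i(C)$, the fixed-point equation gives

$$S\preceq C\preceq2I_d/d,\qquad H_iCH_i\preceq4m^2C. \tag{C.2}$$

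**Step 4: running the script.** Let $z_S$ be the output of the script on $H=(H_1,\dots,H_m)$ when its seeds are replaced by draws from $\mathcal N(0,S)$. We show that its law is samplable.

Replace each $e^{bH_i}$ by $(I+bH_i/n')^{n'}$. This causes a uniformly small error for large $n'$. The computation now consists of linear combinations and of multiplications by the $H_i$.

Say that a vector is $\Gamma$-dominated if its covariance is at most $\Gamma^2C$. By (C.2), draws from $\mathcal N(0,S)$ are $1$-dominated, and multiplication by $H_i$ multiplies the constant by at most $2m$. Constants add under sums. Every vector to be multiplied is thus a centered Gaussian with a computable domination constant.

By (C.1) and the Lipschitz property of $P_i$, we can replace each multiplication by $P_i$ with an arbitrarily small total error. Since $\mathcal N(0,C)$ is samplable, so is the law of $z_S$.

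Finally, $z_S=\sum_kc_kM_k\xi_k$ with $\xi_k\sim\mathcal N(0,S)$ and $S\preceq I_d/d$. Hence

$$|z_S|_2^2=\sum_kc_k^2\,\mathrm{Tr}(M_kSM_k^\top)\le|z(H)|_2^2\le\nu^2.$$

**Step 5: the output.** Let $\hat x$ be the result of $N'$ exact gradient steps of size $1/L$ from $x_0$. The classical bound [15] gives $f(\hat x)-f_\star\le2L/(N'+4)$. Running $4N'$ steps instead, we may assume $f(\hat x)-f_\star\le L/(2N')$.

By Steps 1 and 4, we can compute a method (4.1) whose output is $x_T=\hat x+u$, with $|u-z_S|_2\le2/N'$ under a suitable coupling.

*If $\mathsf M$ does not halt*, then $|u|_2\le3/N'$. Smoothness and the inequality $\|\nabla f(\hat x)\|^2\le2L(f(\hat x)-f_\star)$ give

$$\mathbf E[f(x_T)-f_\star]\le2\big(f(\hat x)-f_\star\big)+L|u|_2^2\le\frac L{N'}+\frac{9L}{N'^2}\le\frac1N.$$

*If $\mathsf M$ halts*, choose contractions $A$ with $|z(A)|_2\ge N'/2$, and take $\phi$ from Lemma 2.2. Let

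$$f=\frac{\lambda_0}2\|\cdot\|^2+\lambda_1\phi,\qquad x_0=x_\star=0,\qquad\Sigma\equiv I_d/d.$$

Then $f\in\mathcal F_{\mu,L}$, $f_\star=0$, $\hat x=0$ and $z_S=z(H)$. By (C.2), Lemma 2.2 applies to $C$, and (2.1) gives $|z(H)|_2\ge N'/2-1$.

The convex function $f$ equals $\frac{\lambda_0}2\|x\|^2$ on the ball of radius $q$, so $f(x)\ge\frac{\lambda_0}2\min(\|x\|,q)^2$ everywhere. Since $z(H)$ is a centered Gaussian, $\mathbf E\|z(H)\|^4\le3K^4$. Hence

$$\big|(\|z(H)\|-q)_+\big|_2\le\frac{\sqrt3K^2}q\le1.$$

It follows that $|\min(\|u\|,q)|_2\ge N'/2-4$, and therefore

$$\mathbf E[f(x_T)-f_\star]\ge\frac{\lambda_0}2\Big(\frac{N'}2-4\Big)^2\ge N.\qquad∎$$
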